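\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\Sa}{\mathcal S}
\newcommand{\Op}{\mathcal O}
\newcommand{\Cu}{\mathcal W}

\title{Convex Multi-Stage Stochastic Programming in Fixed Dimension\\
in Time $\exp(T^{o(1)})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider convex stochastic programs with $T$ stages and decisions in $\R^d$. The
driving process may have arbitrary dimension and dependence, and is accessible only
through a conditional sampler. Known general guarantees are exponential in $T$ or, when
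the total error may be $\varepsilon T$, in a power of $1/\varepsilon$.

We show that for every fixed $d$ these powers can be made arbitrarily small. An online
algorithm attains any inverse-polynomial total error with $\exp(T^{o(1)})$ samples and
operations, and error $\varepsilon T$ with $\exp(\varepsilon^{-o(1)})$ per decision. No
smoothness, strong convexity or mixing is assumed. In particular, no lower bound
$\exp(T^c)$ with $c>0$ holds in any fixed dimension. The proof is an induction on $d$.
Whenever an error in the cost-to-go functions can influence much earlier decisions, it
travels along a direction of the state space that can be found in advance and eliminated.
\end{abstract}

\section{Introduction}

The operator of a reservoir, a battery or a warehouse controls a few quantities, but
faces prices and demands whose forecasts depend on a long and high-dimensional history.
At stage $t$ the operator sees $\xi_t$, chooses $x_t\in\R^d$ and pays a convex cost
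$f_t(x_{t-1},x_t,\xi_t)$. If the $\xi_t$ are independent and $d$ is fixed, dynamic
programming solves the problem in polynomial time. If they are dependent, each history has
its own cost-to-go function, and the standard remedy is to sample a tree of size
exponential in $T$. Shapiro and Nemirovski \cite{SN} argued that multi-stage problems are
for this reason intractable in general.

Zhang and Jaillet \cite{ZJ} observed that only the decisions along the realized history
are needed. Their online mirror descent stochastic approximation (MDSA) reaches total
error $\varepsilon T$ with work linear in $T$. The work is exponential in
$\varepsilon^{-2}$, however, so for a fixed total error it is again exponential in $T$.

We prove that dependence between stages is far less costly than these bounds suggest.
For fixed $d$, Lipschitz constant $L$ and total error $\delta$, put $N=T(2+L/\delta)$.
Theorem~\ref{thm:main} gives, for every integer $k\ge1$, an online algorithm with cost
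\[
\exp\big(C^{k^2}\,T^{C/k}\,(\log N)^{Ck}\big),\qquad C=C(d).
\]

\subsection{Existing algorithms and comparison}

Table~\ref{tab} summarizes the closest results. The first two rows apply in every
dimension, while ours is a result for fixed dimension.

\begin{table}[htbp]
\centering\small
\caption{Bounds for total error $\varepsilon T$, with $d$ and $L$ fixed. The SDDP row
counts iterations.}\label{tab}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|l|l|l}\hline
Algorithm & Randomness & General $\varepsilon$ & $\varepsilon=1/T$\\\hline
Sampled trees \cite{Sh}, DSA \cite{LZ} & arbitrary & $(T/\varepsilon)^{O(T)}$ & $T^{O(T)}$\\
Online MDSA \cite{ZJ} & arbitrary &
$T\min\{e^{O(\varepsilon^{-2})},\varepsilon^{-O(T)}\}$ & $T^{O(T)}$\\
SDDP \cite{Le} & independent & $O(T\varepsilon^{-d-1})$ & $O(T^{d+2})$\\
This paper & arbitrary & $T\exp(\varepsilon^{-o(1)})$ & $\exp(T^{o(1)})$\\\hline
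\end{tabular}
\end{table}

\textbf{Nested sampling.} Sample average approximation \cite{Sh}, sparse sampling
\cite{KMN} and dynamic stochastic approximation (DSA) \cite{LZ} nest one level of
simulation per stage. For Lipschitz nested expectations, multilevel Monte Carlo reduces the
scenario count to $\varepsilon^{-2}\log^{2T-2}(1/\varepsilon)$ \cite{SHK}, which is still
exponential in $T$.

\textbf{Evaluation on demand.} The methods of \cite{ZJ} and of Cetin, Chen and Goldberg
\cite{CCG} run an iteration on the entire tree conceptually, and evaluate only the iterates
they need. The nesting depth is then the number of iterations, a power of $1/\varepsilon$.
Goldberg and Chen \cite{GC} had used this principle for optimal stopping; see also
\cite{AA}. We use it too. Our task is to design an iteration that finishes in $T^{o(1)}$
rounds.

\textbf{Cutting planes and grids.} Stochastic dual dynamic programming (SDDP) \cite{PP}
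is polynomial in $T$ for fixed $d$ \cite{Lan,ZS,Le}, and there are approximation schemes
for scalar states \cite{HN}. These methods share one cost-to-go function among all
histories, which requires independence.

\textbf{Borrowed tools.} We smooth with the log-Laplace transform that underlies the
entropic barrier \cite{BE,KV}. Policy improvement with moves that last many stages follows
\cite{SPS}. We also use exponentiated gradient \cite{KW}, online gradient ascent \cite{Zi},
and the replacement of a constraint by a penalty in online learning \cite{CO}.

\subsection{Contributions}

\textbf{An exponent smaller than every power of the horizon.} Theorem~\ref{thm:main}
controls the total expected cost of the implemented policy, and counts computation as well
as samples. Corollary~\ref{cor} replaces the exponent $\varepsilon^{-2}$ of \cite{ZJ} by
$\varepsilon^{-o(1)}$ in fixed dimension.

\textbf{Elimination of a state variable.} Suppose an affine function of the state varies
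little along near-optimal trajectories. Then the control problem reduces to a small number
of problems in dimension $d-1$ (Lemmas~\ref{lm:compute} and~\ref{lm:track}).

\textbf{A dichotomy for the propagation of errors.} Either such a function can be found
by solving shorter problems, or the error in the cost-to-go function is locally constant and
hence harmless (Lemma~\ref{lm:compare}).

\section{Setup}

\subsection{Objectives and oracles}

Let $\xi_1,\dots,\xi_T$ take values in standard Borel spaces. Let
$\mathcal X_0,\dots,\mathcal X_T$ be nonempty compact convex subsets of $\Q=[-1,1]^d$, and
fix $x_0\in\mathcal X_0$. We consider
\begin{equation}\label{P}\tag{$\mathcal P$}
\inf\ \E\sum_{t=1}^T f_t(x_{t-1},x_t,\xi_t),
\end{equation}
where $x_t\in\mathcal X_t$ may depend on $\xi_{1:t}$ and on private random numbers. The
\emph{error} of a policy is its expected cost minus this infimum.

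\begin{assumption}\label{as}
Each $f_t$ is measurable, is convex and $L$-Lipschitz in $(x_{t-1},x_t)$, and is integrable
at some fixed $(x_{t-1},x_t)$. The algorithm can sample $\xi_{t+1}$ exactly given any
history $\xi_{1:t}$, evaluate $f_t$, and project onto $\mathcal X_t$.
\end{assumption}

Each oracle call and each operation on real numbers costs one unit. Only the variables
that link consecutive stages count toward $d$. An evaluation of $f_t$ may involve any
number of local variables, including the inner maximization in the saddle point model of
\cite{ZJ}. Constraints linking consecutive stages can be imposed by a penalty, because $L$
enters the exponent only through $\log N$.

\subsection{Tree problems and rounds}\label{sec:tree}

Let $N\ge2$ and let $\Pi$ be the projection onto $\Q$. A function $G$ is \emph{admissible}
if it is convex and $N$-Lipschitz for $\|\cdot\|_1$ on $\Q$, and
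$G(x)=G(\Pi x)+N\|x-\Pi x\|_1$ on $\R^d$. Such a function is convex and $N$-Lipschitz on
$\R^d$. Finite-valued suprema of admissible functions are admissible.

A \emph{tree problem} of dimension $d$, depth $T\le N$ and size $N$ lives on a complete
binary tree. Each internal node $v$, with children $v0,v1$, carries an admissible function
$f_v$ on $\R^{3d}$. Each leaf carries an admissible function $V_v$. All are bounded by $N$
on the unit cube and can be evaluated. Define
\[
(\T W)_v(x)=\min_{y_0,y_1}\Big\{f_v(x,y_0,y_1)+\tfrac12W_{v0}(y_0)+\tfrac12W_{v1}(y_1)\Big\},
\qquad V=\T V\ \text{ at internal nodes}.
\]
If $W$ is $N$-Lipschitz, the minimum is attained in $\Q^2$. To \emph{solve} the problem is
to find every $V_v$ within $1/N$. It suffices to know the data within $1/(10NT)$.

Algorithms attach a table of numbers, called a \emph{label}, to every node. A
\emph{round} has two parts. First, each node estimates polynomially many conditional
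expectations over a uniformly random path through it, to inverse-polynomial accuracy. The
integrands are polynomially bounded, and are computed from the data and labels at the
nodes of the path and their children. Second, labels are updated from the root downward,
each from the information at the node, its ancestors and their children. Backward induction
on a grid takes $T$ rounds. If $d=0$, one round suffices.

\begin{lemma}\label{lm:lazy}
Suppose an algorithm has $R$ rounds, and that all the polynomials above, including the
work per node, are at most $N^a$. Then the final label of the root can be computed with
$N^{O(aR)}$ operations and evaluations of the data, with failure probability at most $1/N$.
\end{lemma}

The proofs of all results are in Appendix~\ref{app}.

\subsection{Outline}

We halve the error of the current estimate of $V$ repeatedly. Each halving cuts the
horizon into $B$ windows. It uses five successive calls to a solver for the windows, and
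$\mathrm{poly}(B,\log N)$ successive calls to a solver in dimension $d-1$. The essential
point is that the first number does not grow with $B$. Section~\ref{sec:dual} introduces
the objects, Section~\ref{sec:elim} contains the reduction, and Section~\ref{sec:online}
assembles the algorithm.

\section{Trajectories, duals and smoothing}\label{sec:dual}

\textbf{Conventions.} Constants depend only on $d$. Cut the times $0,\dots,T$ into $B$
\emph{windows} of $2^\nu$ consecutive times; the last may be shorter. A \emph{dyadic
interval} of level $l\in\{1,\dots,\nu\}$ consists of the times in $[j2^l,(j+1)2^l)$ for some
integer $j$. A quantity is \emph{modest} if it is bounded by a fixed polynomial in $B$ and
$\log N$. A \emph{call} solves, in parallel, polynomially many tree problems per node, of
depth at most $2^\nu$ and size $N^{O(1)}$.

Since $d$ is fixed, minimizations, integrals, multipliers and convex envelopes at a single
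node are computed on grids in polynomial time. Grid, sampling and solver errors can be made
smaller than any fixed power of $1/N$. Below they only add up over polynomially many terms
or are multiplied by fixed powers of $N$, and once a square root is taken. Every tolerance
we need has a modest reciprocal. We call these errors \emph{negligible} and omit them. In
particular, we identify a starting point with the nearest grid point.

\textbf{Trajectories.} Let $v_0,v_1,\dots$ be a uniformly random path. Write $\E_u$ for
expectation given the path and all private coins up to time $u$, and $G_u$ for $G_{v_u}$.
A \emph{trajectory} is a bounded adapted process $x_u$. Its cost at time $u$ is
$f_u[x]=f_{v_u}(x_u,y_0,y_1)$, where $y_i$ is the conditional mean of $x_{u+1}$ given
that the path moves to child $i$. Thus a trajectory may split at random at any step. The
cost is convex in $x$. Put $f_{s,t}=\sum_{s\le u<t}f_u$.

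\textbf{Duals.} Suppose $G=\T G$ at times $s,\dots,t-1$. The \emph{excess} of $x$ is
\[
a_u[x]=f_u[x]+\E_uG_{u+1}(x_{u+1})-G_u(x_u)\ge0,\qquad A_{s,t}=\textstyle\sum_{s\le u<t}a_u .
\]
A \emph{dual} on $[s,t]$ is a family of affine functions $\lambda_v\le G_v$, with slopes in
$[-N,N]^d$, such that $\lambda\le\T\lambda$ before time $t$. For any $x$, the minimax theorem,
applied node by node, gives a \emph{tangent dual} with $\lambda_s(x)=G_s(x)$. Define the
\emph{gap} and the \emph{reduced cost} by
\[
F(x,\lambda_u)=G_u(x)-\lambda_u(x)\ge0,\qquad
\bar f_u[x]=f_u[x]+\E_u\lambda_{u+1}(x_{u+1})-\lambda_u(x_u)\ge0 .
\]
Then
\begin{equation}\label{eq:super}
\E_uF(x_{u+1},\lambda_{u+1})-F(x_u,\lambda_u)=a_u[x]-\bar f_u[x].
\end{equation}
So the gap is a nonnegative supermartingale, up to the excess. We will use Doob's
inequality in this form without further comment.

The next lemma produces a nearly optimal trajectory whose endpoint can be split toward
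every point with a small gap.

\begin{lemma}\label{lm:smooth}
Let $G_t$ be admissible and $1/\beta$ be modest. From a point $x$ at time
$s\in[t-2^\nu,t)$, two successive calls produce a dual $\lambda$ and a trajectory $y$, with
values in $\Q$ after time $s$, such that for some $\kappa=O(\log N)$, $\kappa\ge d+2$:
\begin{enumerate}
\item[(a)] $\E_sA_{s,t}[y]\le\kappa\beta$ and $F(x,\lambda_s)\le(d+2)\beta$;
\item[(b)] whenever $\epsilon\ge0$ and $8\epsilon F(x',\lambda_t)\le\beta$,
\[
G_t\big(y_t+\epsilon(y_t-x')\big)+\epsilon G_t(x')\le(1+\epsilon)G_t(y_t)+(d+2)\beta .
\]
\end{enumerate}
\end{lemma}

We call $(y,\lambda)$ the \emph{smoothed pair} from $x$ to time $t$.

\section{Removing one dimension}\label{sec:elim}

Suppose we know admissible functions $\widehat V$ with $|\widehat V-V|\le\mathcal E$. Rescale
the costs so that $\mathcal E=1/(2B)$, replacing $N$ by a fixed power of $N$. On the last
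window let $U=V$. On a window followed by $i\ge1$ others, let $U$ be the value function with
terminal data $\widehat V+2i\mathcal E$ at the last time of that window. One call computes $U$,
and
\[
V\le U\le V+1,\qquad \T U\le U,\qquad \T U=U\ \text{ except at the last time of a window}.
\]
In this section, excess, duals and gaps refer to $U$ and stay inside one window.

\subsection{A library of options}

For every node $v$, later time $t$ in its window, and grid point $x\in3\Q$, the
\emph{library} contains the following objects.
\begin{enumerate}
\item A \emph{greedy} trajectory from $x$, which has zero excess, and a tangent dual at $x$.
\item The smoothed pair from $x$ to time $t$.
\item For any two duals $\lambda,\lambda'$ from items 1 and 2 that are defined from $v$ to time
$t$, and any power of two $1\le H\le N^{O(1)}$, the \emph{follower}. This is the trajectory
from $x$ that is optimal for the terminal cost
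\begin{equation}\label{eq:follower}
U_t-\frac1{2H}\sum_{\mu\in\{\lambda,\lambda'\}}\min\{F(\cdot,\mu_t),F(x,\mu_v)\}.
\end{equation}
\end{enumerate}
The function \eqref{eq:follower} is convex and $N$-Lipschitz. The library takes three
successive calls, and its trajectories use no private coins.

Fix $K\ge200$ and $\rho\le1/12$, with $K$ and $1/\rho$ modest. An \emph{option} consists of
two library trajectories $y^\pm$ with the same root and end time, two library duals
$\lambda,\lambda'$ defined there, and an offset $o\in(\rho/4)\mathbb Z$ with $|o|\le1/2$. Put
\[
z=\tfrac12(y^+-y^-),\qquad \bar y=\tfrac12(y^++y^-)+oz,\qquad \bar W=W-\lambda' .
\]
Reduced costs refer to $\lambda'$. The option \emph{expires} at the first time $\bar\sigma=u$
which is its end time or at which
\[
\sum_{\pm}\Big(\sum_{u'\le u}\bar f_{u'}[y^\pm]+\bar U_{v_u0}(y^\pm_{v_u0})
+\bar U_{v_u1}(y^\pm_{v_u1})\Big)>K .
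\]
Choose a hyperplane through $0$ on which $\lambda'_v-\lambda_v$ is constant. Let $\Cu_v$ be
the cube of half-side $9\sqrt d$ in it, centered at $0$.

A \emph{plan} consists of a trajectory $x$, a martingale $P$ with $|P|\le\rho$, and a stopping
time $\sigma\le\bar\sigma$. We require that $w_u=x_u-\bar y_u-P_uz_u$ lie in $\Cu_u$ for
$u<\sigma$, and in $\mathcal D=[-9d,9d]^d$ for $u=\sigma$. The plan pays the running cost
\[
g_u=\max_{|r|\le\rho}\Big\{\bar f_u[x+(r-P_u)z]+2\big(\bar U_u(x_u+(r-P_u)z_u)-K\big)_+\Big\}
\ \ge\ \bar f_u[x].
\]
The maximum makes this cost insensitive to the position of the plan along $z$. Given
admissible $W$ with $|W-U|\le2$, let $\Op_v(w,p)$ be the infimum of
$\E[\sum_{u<\sigma}g_u+\bar W_\sigma(x_\sigma)]$ over plans that start at $v$ from
$(w,P)=(w,p)$. Here $v$ precedes expiry and $w\in\Cu_v$.

Let $g^0$ be the running cost of the plan $x=\bar y$, $P=0$. The expiry rule gives
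\begin{equation}\label{eq:anchor}
\sum_{u<\bar\sigma}g^0_u\le K,\qquad
\bar U_u(\bar y_u+rz_u)\le K\quad(u\le\bar\sigma,\ |r|\le\rho).
\end{equation}
Put $\Gamma_u=3K-\sum_{u'<u}g^0_{u'}$. For $\alpha\in[0,1)$, let $\Sa_\alpha W$ be the largest
admissible family $W'$ such that $W'\le W$, $W'\le\T W$ and, for all options and all $v,w,p$,
\begin{equation}\label{eq:S}
\bar W'_v\big(\bar y_v+(1-\alpha)(w+pz_v)\big)\le(1-\alpha)\Op_v(w,p)+\alpha\Gamma_v .
\end{equation}
In words, we may stay, take one optimal step, or play an option while a fraction $\alpha$
follows $\bar y$. An admissible $W$ is \emph{$\alpha$-stable} if $V\le W\le U$ and
$W\le\alpha+\Sa_\alpha W$.

\begin{lemma}\label{lm:S}
\begin{enumerate}
\item[(a)] $\Sa_\alpha W$ is monotone, concave and nonexpansive in $W$, and nondecreasing in
$\alpha$.
\item[(b)] If $V\le W\le U$ and $\T W\le W$, the same holds for $\Sa_\alpha W$.
\item[(c)] Let $W$ be $\alpha$-stable. Every plan starting at time $s$ satisfies
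\begin{equation}\label{eq:plan}
\bar W_s\big((1-\alpha)x_s+\alpha\bar y_s\big)\le4\alpha K+
\E_s\Big[\sum_{u<\sigma}g_u+\bar W_\sigma(x_\sigma)\Big].
\end{equation}
For $\psi\in\{V-U,W-U\}$, every library trajectory $y$ on $[s,t]$ and every stopping time
$\sigma\in[s,t]$,
\begin{equation}\label{eq:lib}
\psi_s(y_s)\le4\alpha K+2\E_sA_{s,t}[y]+\E_s\psi_\sigma(y_\sigma).
\end{equation}
\end{enumerate}
\end{lemma}

Before stopping, a plan has a $(d-1)$-dimensional state $w$ and a scalar state $P$ that does
not affect its running cost. We handle $P$ by a multiplier and the stopping time by
exponentiated gradient.

\begin{lemma}\label{lm:compute}
Let $1-\alpha=(1-\alpha')(1-\iota)$, with $\alpha'\ge0$ and with $1/\iota$ and $1/\epsilon$
modest. Given $W$, a modest number of rounds and of successive calls in dimension $d-1$
produce admissible $\widehat W$ with
$\Sa_{\alpha'}W-\epsilon\le\widehat W\le\Sa_\alpha W+\epsilon$.
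\end{lemma}

\subsection{What the options can achieve}

The algorithm does not know the trajectories in the next two lemmas; they serve only in the
analysis. The first lemma says that options can imitate a trajectory for as long as two
library duals separate its neighbors.

\begin{lemma}\label{lm:track}
Let $K_1\ge2$ and $1/\epsilon$ be modest, and let $K=100K_1$. There are $\rho$ and $\alpha_*$,
with modest reciprocals, such that the following holds for all $\alpha\le\alpha_*$ and all
$\alpha$-stable $W$.

Let $s$ lie in a dyadic interval ending at $t$, and let $\sigma\in[s,t]$ be a stopping time.
Let $X$ be a trajectory and $\lambda$ a library dual on $[s,t]$. Suppose we are given two
triples $(\lambda',X^+,X^-)$. In each, $\lambda'$ is a library dual on $[s,t]$, and $X^\pm$ are
trajectories in $3\Q$ with average $X$ and $\E_sA_{s,t}[X^\pm]\le K_1$. Suppose that at each
time $u\in[s,\sigma)$ at least one triple satisfies, with $\ell=\lambda'-\lambda$,
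\begin{equation}\label{eq:valid}
\ell_u(X^+_u)-\ell_u(X^-_u)\ge\frac{1+F(X^+_u,\lambda_u)+F(X^-_u,\lambda_u)}{K_1},
\qquad F(X^\pm_u,\lambda'_u)\le K_1 .
\end{equation}
Then $W_s(X_s)\le\epsilon+\E_s[f_{s,\sigma}[X]+W_\sigma(X_\sigma)]$.
\end{lemma}

A stable $W$ need not be close to $V$. But $W-V$ is nearly the same along any two good
trajectories, and this is all that matters for choosing between them. For trajectories that
start at a common point at time $s$, write
\[
\C^W_\sigma[x]=\E\big[f_{s,\sigma}[x]+W_\sigma(x_\sigma)\big]-V_s(x_s).
\]
This is convex in $x$. Also, $\C^V_\sigma$ is nonnegative and nondecreasing in $\sigma$.

\begin{lemma}\label{lm:compare}
Let $\eta\le1/10$, with $1/\eta$ modest. There are parameters $\beta,\theta,K,\rho,\alpha$, with
$K$ and the reciprocals of the others modest, with $\kappa\beta\le\eta$ and
$\omega:=(\nu+1)\theta\le\eta\beta/B$, such that the following holds.

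Let $x^*$ and $\hat x$ be trajectories in $\Q$ from a common point, with $\C^V_T[x^*]=0$ and
$\C^V_T[\hat x]\le5$. Fix a time $t_0$, and up to that time put
\[
X=(1-\theta)x^*+\theta\hat x,\qquad Y=(1-\omega)\hat x+\omega x^* .
\]
For every $\alpha$-stable $W$ there is a stopping time $\tau\ge t_0$ with
\[
\C^W_{t_0}[X]+\C^V_{t_0}[Y]\le\C^W_\tau[\hat x]+O(\eta).
\]
\end{lemma}

Here is the idea. We run an auxiliary trajectory that splits whenever a cheap split changes
$V-U$ or $W-U$ noticeably. Both functions are bounded, so this happens only a modest number
of times. Between splits, Lemma~\ref{lm:smooth}(b) forces both functions to be nearly constant
on the set where the gap of the smoothed dual is small. If $X$ and $Y$ both lie in that set,
they have the same value of $W-V$. If one of them does not, the smoothed dual separates it
from the auxiliary trajectory, and Lemma~\ref{lm:track} applies.

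\section{Efficient online implementation}\label{sec:online}

\subsection{Halving the error}

Take $\eta=c_0/B^2$ for a small constant $c_0$, and take the parameters of
Lemma~\ref{lm:compare}. Put
\[
n=\lceil1/\alpha\rceil,\qquad J=\lceil n/\eta\rceil,\qquad \iota=\alpha/(4J),\qquad
1-\alpha_j=(1-\alpha)(1-\iota)^{-j}.
\]
Then $0\le\alpha_j\le\alpha$ for $j\le3J$.

\medskip
\noindent\fbox{\parbox{0.97\linewidth}{
\textbf{Algorithm 1} One phase
\begin{enumerate}
\item From $\widehat V$, compute $U$ and the library. Set $\widehat W^0=U$.
\item For $j<J$, obtain $\widehat W^{j+1}$ from $\widehat W^j$ by Lemma~\ref{lm:compute}, with
parameters $\alpha_j,\alpha_{j+1}$ and $\epsilon=\eta/J$. Let $G=J^{-1}\sum_{j<J}\widehat W^j$.
\item From every node and grid point, compute the trajectory of Lemma~\ref{lm:smooth} for the
next $2^\nu$ steps, or until the leaves, with terminal cost $G$.
\item Estimate the expected cost of concatenating these trajectories down to the leaves.
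Return the largest admissible functions below these estimates.
\end{enumerate}}}
\medskip

\begin{theorem}\label{thm:tree}
Algorithm 1 halves the bound on $|\widehat V-V|$. It uses at most five successive calls in
dimension $d$, a modest number of successive calls in dimension $d-1$, and a modest number of
further rounds. Consequently, for every integer $k\ge1$, tree problems can be solved in
$C^{k^2}T^{C/k}(\log N)^{Ck}$ rounds, with work $N^{C^k}$ per node and round, where $C=C(d)$.
\end{theorem}

\subsection{The online algorithm}

At stage $t$, the algorithm considers a sampled scenario tree of polynomial degree rooted at
the observed history, and views it as a binary tree problem. It evaluates the root's
cost-to-go function by Theorem~\ref{thm:tree} and Lemma~\ref{lm:lazy}, drawing a sample only
when it is requested. It then decides greedily.

\begin{theorem}\label{thm:main}
For every $d$ there is a constant $C$ with the following property. Let
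Assumption~\ref{as} hold, let $\delta>0$, and put $N=T(2+L/\delta)$. For every integer
$k\ge1$, there is an online algorithm for \eqref{P} with error at most $\delta$ that uses at
most
\[
\exp\big(C^{k^2}\,T^{C/k}\,(\log N)^{Ck}\big)
\]
oracle calls and operations. For $k=\lceil(\log N)^{1/3}\rceil$, this is
$\exp\exp O((\log N)^{2/3})=\exp(N^{o(1)})$.
\end{theorem}

\begin{corollary}\label{cor}
For fixed $d$ and $L$, error $\varepsilon T$ can be attained online with
$\exp(\varepsilon^{-o(1)})$ oracle calls and operations per decision as $\varepsilon\to0$,
uniformly in $T$.
\end{corollary}

\section{Conclusion}

In fixed dimension, convex multi-stage stochastic programs with arbitrary dependence can be
solved faster than $\exp(T^c)$ for every $c>0$. Any exponential or stretched-exponential
lower bound must therefore let the dimension of the decisions grow.

The result is asymptotic. Its constants are very large, and we do not propose Algorithm 1
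for practical use. We also do not obtain a polynomial or quasi-polynomial bound. The
remaining loss comes from solving the windows afresh in each phase, and it would be
interesting to know whether that work can be shared.

\appendix
\section{Proofs of main-text results}\label{app}

\subsection{Two counting lemmas}

\begin{lemma}\label{lm:var}
Let $Z_i\in[0,b]$ be adapted, with $\E_iZ_{i+1}\le Z_i+a_i$ and $a_i\ge0$. Put
$A=\E\sum a_i$ and $\Delta_i=Z_{i+1}-Z_i$. Then $\E\sum|\E_i\Delta_i|\le b+2A$ and
$\E\sum\Delta_i^2\le b^2+2bA$.
\end{lemma}

\begin{proof}
Sum the inequality $|\E_i\Delta_i|\le2a_i-\E_i\Delta_i$ and the identity
$\Delta_i^2=(b-Z_{i+1})^2-(b-Z_i)^2+2(b-Z_i)\Delta_i$.
\end{proof}

The lemma also applies to $Z$ sampled at increasing stopping times.

For the second lemma, each dyadic interval $I$ has a stopping time $\tau_I\in I\cup\{\infty\}$
at which it becomes \emph{spoiled}. We traverse a range of times covered by $B$ disjoint
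dyadic intervals, as follows. At time $u$, take the largest dyadic $I\ni u$ inside one of
them with $u<\min\{\tau_I,\max I\}$, and make a \emph{move}. The move terminates the
traversal or ends at a later time in $I$. If there is no such $I$, take a single step.

\begin{lemma}\label{lm:cover}
Suppose that each move, with conditional probability at least $1/2$, terminates the
traversal or reaches $\min\{\tau_I,\max I\}$. If the expected number of spoiled intervals is
$m$, the expected number of moves and steps is at most $5(B+m)$.
\end{lemma}

\begin{proof}
An interval is used only if it is one of the $B$ maximal ones or its parent is spoiled. Once
used, it is used at most twice in expectation. This gives $2(B+2m)$ moves. A step from $u$ is
taken only if $u$ ends a maximal interval, or the smallest dyadic interval containing $u$ and
$u+1$ is spoiled. This gives $B+m$ steps.
\end{proof}

We bound $m$ in the same way each time. Suppose $I$ is spoiled when the conditional
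expectation of a nonnegative quantity attached to $[u,\max I]$ first exceeds $c$. Intervals
of one level are disjoint. So $c$ times the expected number spoiled at that level is at most
the expected total of the quantity over disjoint stopping intervals.

\subsection{Proof of Lemma \ref{lm:lazy}}

Use $N^{O(a)}$ sampled paths for each estimate. By Hoeffding's inequality and a union bound
over the rounds and the $2^{T+1}$ nodes, all estimates are accurate with probability at least
$1-1/N$. Compute a label only when it is requested, and store it. A label depends on
$N^{O(a)}$ labels of the preceding round. \qed

\subsection{Proof of Lemma \ref{lm:smooth}}

At a node of depth $t$, let $\mathcal M\subset\R^{d+1}$ be the convex set of affine minorants
of $G_t$ with slopes in $[-N,N]^d$. Define
\[
\Theta(x)=\beta\log\int_{\mathcal M}e^{\mu(x)/\beta}\,d\mu .
\]
This function is convex and $N$-Lipschitz, and its Hessian is $N^{O(1)}$. The conjugate of
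$G_t$ is Lipschitz on $[-N,N]^d$ with a constant depending only on $d$. Hence
$|\Theta-G_t|=O(\beta\log N)$ on $\Q$. Let $y$ be optimal for the terminal cost $\Theta$. Its
expected excess is $O(\beta\log N)$.

Let $\lambda_t$ be the mean of $\mu\in\mathcal M$ under the density proportional to
$e^{-F(y_t,\mu)/\beta}$. Its slope is $\nabla\Theta(y_t)$, so $y$ is also optimal for the terminal
cost $\lambda_t$. (An error $\epsilon$ in the first optimization becomes
$N^{O(1)}\sqrt\epsilon$ here.) Let $\lambda$ be the tangent dual at $x$ of this second problem,
with terminal value $\lambda_t$.

For $\mu_0\in\mathcal M$, the map $\mu\mapsto(1-r)\mu+r\mu_0$ sends $\mathcal M$ into itself, with
Jacobian $(1-r)^{d+1}$. First take $\mu_0$ tangent at $y_t$. Then
\[
\int e^{-F(y_t,\mu)/\beta}d\mu\ \ge\ (1-r)^{d+1}\int e^{-(1-r)F(y_t,\mu)/\beta}d\mu .
\]
Differentiating at $r=0$ gives $F(y_t,\lambda_t)\le(d+1)\beta$. Hence
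$\lambda_s(x)=\E_s[f_{s,t}[y]+\lambda_t(y_t)]\ge G_s(x)-(d+1)\beta$, which proves (a).

For general $\mu_0$, the same substitution in $\int F(x',\mu)e^{-F(y_t,\mu)/\beta}d\mu$ gives
\[
F(x',\lambda_t)\ge r(1-r)^{d+1}e^{-rF(y_t,\mu_0)/\beta}F(x',\mu_0).
\]
Take $1/r=d+2+F(y_t,\mu_0)/\beta$. Then $F(x',\mu_0)\le e^2F(x',\lambda_t)/r$. Under the
hypothesis of (b), it follows that $\epsilon F(x',\mu_0)\le(d+2)\beta+F(y_t,\mu_0)$. Therefore
\begin{align*}
\mu_0\big(y_t+\epsilon(y_t-x')\big)
&=(1+\epsilon)\big(G_t(y_t)-F(y_t,\mu_0)\big)-\epsilon\big(G_t(x')-F(x',\mu_0)\big)\\
&\le(1+\epsilon)G_t(y_t)-\epsilon G_t(x')+(d+2)\beta .
\end{align*}
Maximize over $\mu_0$. \qed

\subsection{Proof of Lemma \ref{lm:S}}

(a) The upper bounds that define $\Sa_\alpha W$ are monotone, concave and nonexpansive in $W$.
These properties pass to the largest admissible minorant. By \eqref{eq:anchor},
$\bar W(\bar y)\le\Gamma$. So by convexity, \eqref{eq:S} for $\alpha'\le\alpha$ implies
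\eqref{eq:S} for $\alpha$.

(b) Let $W'=\Sa_\alpha W$. Since $\Op_v(w,p)\ge\bar V_v(\bar y_v+w+pz_v)$, the family $V$
satisfies all the constraints, and so $V\le W'$. We check that $\T W'$ satisfies them too.
First, $\T W'\le\T W\le W$.

Next take a plan starting at time $u$, and put $x'=(1-\alpha)x+\alpha\bar y$. If it stops at
once, then $(1-\alpha)\bar W(x_u)+\alpha\Gamma_u\ge\bar W(x'_u)$, which suffices. Otherwise
\[
(1-\alpha)g_u+\alpha(\Gamma_u-\Gamma_{u+1})\ge\bar f_u[x'].
\]
Moreover, $1-\alpha$ times the plan's remaining cost, plus $\alpha\Gamma_{u+1}$, is at least
$\bar W'(x'_{u+1})$. This follows from \eqref{eq:S} if the plan continues at $u+1$, and from
convexity if it stops. So the right side of \eqref{eq:S} is at least $(\T W'-\lambda')(x'_u)$.

(c) Inequality \eqref{eq:plan} follows from \eqref{eq:S}, $\Op\ge-1$ and $\Gamma\le3K$. For
$\psi=V-U$, \eqref{eq:lib} follows from $V=\T V$. For $\psi=W-U$, use the option with
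$y^\pm=y$ and $\lambda'$ tangent at $y_s$, and stop $y$ at $\sigma\wedge\bar\sigma$. Then
\eqref{eq:plan} gives
\[
\psi(y_s)\le4\alpha K+\E_sA_{s,t}[y]+\E_s\psi(y_{\sigma\wedge\bar\sigma}).
\]
By \eqref{eq:super} and Doob's inequality, $\p_s(\bar\sigma<t)\le4\E_sA_{s,t}[y]/K$. Finally,
$\psi$ takes values in $[-1,0]$. \qed

\subsection{Proof of Lemma \ref{lm:compute}}

For each option, node and $(w,p)$ we compute, within $O(\epsilon)$, a number
$\widehat\Op(w,p)$ such that
\begin{equation}\label{eq:sandwich}
\widehat\Op(w,p)\le\Op(w,p)+\epsilon,\qquad
\Op\big((1-\iota)(w,p)\big)\le(1-\iota)\widehat\Op(w,p)+\iota\Gamma .
\end{equation}
It is $N^{O(1)}$-Lipschitz in $(w,p)$, so a grid suffices. Define $\widehat W$ in the same way
as $\Sa_\alpha W$, with $\widehat\Op$ in place of $\Op$. Since
$\alpha=\alpha'+(1-\alpha')\iota$, the lemma follows from \eqref{eq:sandwich} after rescaling
$\epsilon$.

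\textbf{Step 1: a relaxation.} Write $v_0$ for the starting node and $v^-$ for the parent of
$v$. The running cost is a convex Lipschitz function $g_v(w_v,w'_{v0},w'_{v1})$, where
$w'_c$ is the conditional mean of $w_{u+1}+(P_{u+1}-P_u)z_c$ at the child $c$. Put
$\Phi_v(\zeta,p)=\bar W_v(\bar y_v+\zeta+pz_v)$. For $|p|\le\rho$ and $w\in\Cu_v$,
\begin{equation}\label{eq:Phi}
\Phi_v\ge-2,\qquad\Phi_v(0,p)\le K+2,\qquad\Phi_v(w,p)\le K+2+\tfrac12g_v(w,\cdot,\cdot).
\end{equation}

A \emph{schedule} assigns a stopping mass $m_v\ge0$ to each node below $v_0$ up to expiry. The
surviving mass is $M_v=M_{v^-}-m_v\ge0$, with $M_{v_0}=1$ and $M=0$ at expiry. A \emph{relaxed
plan} has $w_{v_0}=w$ and consists of a schedule together with variables
\[
w_v\in\Cu_v,\quad\zeta_v,\zeta'_v\in\mathcal D,\quad p_v,p'_v\in[-\rho,\rho],\quad n_v\ge0,
\quad b_{v0}=-b_{v1}\in[-2\rho,2\rho].
\]
The vectors $w'_v$ are determined by the balance equations
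\begin{equation}\label{eq:balance}
M_{v^-}(w'_v-b_vz_v)=M_vw_v+m_v\zeta_v+n_v\zeta'_v .
\end{equation}
Here $b$ is the increment of $P$, and $n$ is extra mass that is borrowed in order to stop. Let
$D=\sum(m_vp_v-M_{v^-}b_v)-p$ along the path, and let $\Lambda=4(K+4)/(\rho\iota)$. The cost of a
relaxed plan is
\begin{equation}\label{eq:relaxed}
\E\Big[\sum_v\Big(M_v(g_v+\epsilon b_{v0}^2)+m_v\Phi_v(\zeta_v,p_v)
+n_v\big(\Phi_v(\zeta'_v,p'_v)+\Lambda\big)\Big)+\Lambda|D|\Big].
\end{equation}
This is convex in the mass-weighted variables. Let $\Psi^*$ be its infimum, and set
$\widehat\Op=\min\{\Phi_{v_0}(w,p),\Psi^*\}$.

Take a plan that does not stop at once, and average it over its private coins. This gives a
relaxed plan with $n=0$, $D=0$ and $\E\sum Mb^2\le\rho^2$. By Jensen's inequality, the first part
of \eqref{eq:sandwich} holds.

\textbf{Step 2: repairing a relaxed plan.} If $\widehat\Op=\Phi_{v_0}(w,p)$, the second part of
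\eqref{eq:sandwich} follows from convexity. Otherwise, pool a relaxed plan with a spare mass
$\iota'=\iota/(1-\iota)$ that starts at $(0,0)$. Draw the masses $n_v$ from the spare mass, and
let $\bar n_v$ be their sum so far. The surviving pool has mass $M_v+\iota'-\bar n_v$ and
mass-weighted $w$-coordinate $M_vw_v$. Its mass-weighted $P$-coordinate is
\[
p+\sum_{\text{so far}}(M_{-}b-mp-np')
=\E_v\sum_{\text{later}}mp-\E_vD-\sum_{\text{so far}}np' ,
\]
where $M_-$ is the mass at the parent and $mp$ stands for the terms $m_vp_v$. Its absolute value
is at most $\rho M_v+|\E_vD|+\rho\bar n_v$. So the pool is a genuine plan, with masses read as
probabilities, as long as
\[
|\E_vD|/\rho+2\bar n_v\le\iota' .
\]
If this would fail at a child of $v$, stop the entire pool at $v$. The left side is a
submartingale, and the tree is binary. So this happens with probability at most
$2(\E|D|/\rho+2\E\bar n)/\iota$. By \eqref{eq:Phi}, it adds at most $K+4$ to the cost. The
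penalties in \eqref{eq:relaxed} cover this loss. By convexity, \eqref{eq:anchor} and
\eqref{eq:Phi}, the spare mass costs at most $\iota'\Gamma$. Dividing by $1+\iota'$ completes the
proof of \eqref{eq:sandwich}.

\textbf{Step 3: the lower-dimensional problem.} Write $\Lambda|D|=\max_{|q|\le\Lambda}qD$, where
$q$ is a function of the path, and put $q_v=\E_vq$. Then
\[
\E[qD]=\E\sum q_v(m_vp_v-M_{v^-}b_v)-q_{v_0}p .
\]
Let $\Psi(m,q)$ be the minimum of the resulting Lagrangian for fixed $m$ and $q$. We only use
schedules with $M\ge\epsilon_0$ before expiry, where $\epsilon_0=N^{-O(1)}$ is negligible. Minimize
out all variables except the $w_v$. What remains is a tree problem with states
$w_v\in\Cu_v$, so of dimension $d-1$, and of size $N^{O(1)}$. One call gives $\Psi(m,q)$, a
minimizer, and the cost-to-go $C_v(w)$ per unit of surviving mass.

We next find a bounded subgradient in $m$. Let $h_v=m_v/M_{v^-}$, and let $\pi_{v_0}$ be a
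subgradient of $C_{v_0}$ at $w$. Going down the tree, let $\pi_{v0},\pi_{v1}$ be optimal
multipliers of \eqref{eq:balance} in the problem $\min\{C_v(w)-\pi_v\cdot w:w\in\Cu_v\}$. Call
the value of this problem $c_v$, and put
\[
c'_v=\min_{\zeta,p}\{\Phi_v(\zeta,p)+q_vp-\pi_v\cdot\zeta\}.
\]
The variable $n_v$ forces $\Phi_v(\zeta,p)-\pi_v\cdot\zeta\ge-\Lambda$ for all $\zeta,p$. Strong
duality gives, for all $w,w',b$,
\[
g_v+\epsilon b_{v0}^2\ge c_v+\pi_v\cdot w-\frac12\sum_{i\in\{v0,v1\}}
\big[\pi_i\cdot(w'_i-b_iz_i)-q_ib_i+h_ic'_i+(1-h_i)c_i\big].
\]
Take a relaxed plan with any schedule $m^*$. Multiply this inequality by $M^*_v$, sum along the
path, and use \eqref{eq:balance}. The result is
\begin{equation}\label{eq:subgrad}
\Psi(m^*,q)\ge\Psi(m,q)+\E\sum_{u<\bar\sigma}(m^*_u-h_uM^*_{u-1})(c'_u-c_u).
\end{equation}

We have $c'_v\ge-2\Lambda$ and $c_v\le C_v(0)\le2K+2$. Also
$\E\sum M(\epsilon b^2-qb)\ge-\Lambda^2/(4\epsilon)$, because the martingale $q_v$ is bounded by
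$\Lambda$. With \eqref{eq:Phi}, this gives
\[
c'_v-c_v\le\max_w\{\Phi_v(w,0)-C_v(w)\}\le K+4+\Lambda+\Lambda^2/(4\epsilon).
\]
Finally, $\sum_{u<\bar\sigma}h_u\le\log(1/\epsilon_0)$. The last term of \eqref{eq:subgrad} is
affine in $m^*$ and vanishes at $m$. Thus it equals $\E\sum_{u<\bar\sigma}s_u(m^*_u-m_u)$, where
$s$ is computed in one round and $|s|\le K_2$ for a modest $K_2$.

\textbf{Step 4: the saddle point.} If $\Phi_{v_0}(w,p)\ge2K+6$, then \eqref{eq:Phi} gives
$\Psi^*\ge\Phi_{v_0}(w,p)$, and we are done. The same holds if
$\Phi_{v_0}(w,p)<2K+6$ and some $\Psi(m,q)$ exceeds $2K+6+2K_2$, by \eqref{eq:subgrad}. So we
may assume that all values $\Psi(m,q)$ encountered are modest. Since
\[
\Psi(m,q)\ge\tfrac\epsilon2\E\sum Mb^2-\Lambda^2/(2\epsilon)-2-2\Lambda
\]
at the minimizer, $\E D^2$ is modest there. Update $q$ by projected gradient ascent in $L^2$,
with gradient $D$. Its average regret is at most $\epsilon$ after a modest number of iterations
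\cite{Zi}.

For the schedule, keep weights $\hat m_v$ at the nodes before expiry, initially $1/T$. Obtain
$m$ by truncating them when their sum along the path reaches $1-\epsilon_0$. The remaining mass
stops at expiry. Let $O=(\sum\hat m-1+\epsilon_0)_+$. The convex surrogate loss
$\E[\sum s\hat m+2K_2O]$ is at least $\E[\sum sm+K_2O]$. At any schedule $m^*$, it is at most
$\E\sum sm^*+2K_2\epsilon_0$. Update
\[
\hat m_v\leftarrow\min\{1,\hat m_ve^{-\chi s'_v}\},\qquad s'_v=s_v+2K_2\p_v(O>0),
\]
with $9\chi K_2\le1$. Use the relative entropy of $m^*$ to $\hat m$, summed along the path and
averaged, as a potential. It is initially at most $1+\log T$. The standard calculation \cite{KW}
bounds the average surrogate regret after $I$ iterations by
\[
\frac{1+\log T}{\chi I}+9\chi K_2^2\,\frac1I\sum_{i\le I}(1+\E O^i).
\]
The terms $K_2\E O^i$ in the surrogate absorb the overflows $\E O^i$. So for modest $1/\chi$ and
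$I$, the average regret of $m$ is at most $\epsilon$.

Run both updates together, and let $\bar\Psi$ be the average of $\Psi(m^i,q^i)$. The regret bound
for $m$ and \eqref{eq:subgrad} give $\bar\Psi\le\Psi^*+\epsilon$. The regret bound for $q$ shows that
the average of the minimizers has cost \eqref{eq:relaxed} at most $\bar\Psi+\epsilon$. Hence
$|\bar\Psi-\Psi^*|\le\epsilon$. \qed

\subsection{Proof of Lemma \ref{lm:track}}

\textbf{Step 1: spoiled intervals.} Consider the eight processes
$Z_u=\log(1+F(X^\pm_u,\mu_u))$, over both triples and $\mu\in\{\lambda,\lambda'\}$. Each takes
values in $[0,O(\log N)]$, and $\E_uZ_{u+1}\le Z_u+a_u[X^\pm]$. Put $c_1=10^{-5}K_1^{-2}$. A dyadic
subinterval $I$ is spoiled at the first $u\ge s$ at which
\[
\E_u\big[A_{u,\max I}[X^\pm]+(Z_{\max I}-Z_u)^2\big]>c_1^2
\]
for one of them. By Lemma~\ref{lm:var}, the expected number of spoiled intervals is modest. We
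traverse $[s,\sigma]$ as in Lemma~\ref{lm:cover}, terminating at $\sigma$.

\textbf{Step 2: one move.} Consider a move from time $u_0<\sigma$ in an interval ending at $t'$.
Choose a triple that satisfies \eqref{eq:valid} at $u_0$. Let $H$ be the largest power of two not
exceeding the numerator in \eqref{eq:valid}. Let $y^\pm$ be the followers from $X^\pm_{u_0}$ to time
$t'$. Among trajectories from their starting points, they minimize
\[
\mathcal L[x]=\E_{u_0}\Big[A_{u_0,t'}[x]+\frac1{2H}\sum_{\mu\in\{\lambda,\lambda'\}}
\big(F(x_{u_0},\mu_{u_0})-F(x_{t'},\mu_{t'})\big)_+\Big].
\]
The interval is unspoiled and $1+F(X^\pm_{u_0},\mu_{u_0})\le2K_1H$. Hence
$\mathcal L[y^\pm]\le\mathcal L[X^\pm]\le3K_1c_1$.

Let $F_u$ be any of the eight gaps of $X^\pm,y^\pm$ against $\lambda,\lambda'$. For a stopping time
$\tau\in[u_0,t']$, \eqref{eq:super} gives
\[
\E(F_{u_0}-F_\tau)_+\le(2H+1)\mathcal L,\qquad\E(F_\tau-F_{u_0})\le\mathcal L .
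\]
Thus $\E|F_\tau-F_{u_0}|\le21K_1Hc_1$. End the move at the first time $\sigma'$ at which one of the
following occurs:
\begin{itemize}
\item time $t'$ or $\sigma$ is reached;
\item one of the eight gaps has changed by more than $H/(100K_1)$;
\item $F(X^\pm,\lambda')>K$, or the options formed from $y^\pm,\lambda,\lambda'$ expire.
\end{itemize}
The second event has probability at most $0.17$, and the third at most $0.11$. So
Lemma~\ref{lm:cover} applies. The expected number of moves and steps is modest, with a bound that
does not depend on $\rho$ or $\alpha$.

Put $y=(y^++y^-)/2$ and $z=(y^+-y^-)/2$. Note that $\ell(x)=F(x,\lambda)-F(x,\lambda')$. Before
$\sigma'$, we have $\ell(y^+)-\ell(y^-)\ge0.96H/K_1$, and
\[
r_u=\frac{2\,(\ell_u(X_u)-\ell_u(y_u))}{\ell_u(y^+_u)-\ell_u(y^-_u)}\in[-0.1,\,0.1].
\]
The function $\ell_u$ is constant in the direction $X_u-y_u-r_uz_u$.

Before $\sigma'$, $r_u$ is a function of the eight processes $\min\{F_u/H,3K_1\}$. Extend this
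function to $[0,3K_1]^8$ with modest first and second derivatives, and use the extension to define
$r_{\sigma'}$. Lemma~\ref{lm:var} and Taylor's formula show that
\begin{equation}\label{eq:rvar}
\E\sum_{u_0\le u<\sigma'}\big(|\E_u(r_{u+1}-r_u)|+(r_{u+1}-r_u)^2\big)\quad\text{is modest.}
\end{equation}

\textbf{Step 3: cutting the move into plans.} Put $\check X=(1-8\rho)X+8\rho y$ and
$\tilde r=(1-8\rho)r$. We cut $\check X$ on $[u_0,\sigma']$ into pieces, each of which is a plan. At the
start of a piece, choose the offset $o$ within $\rho/8$ of $\tilde r$. While the piece lasts, let
$P_u=\tilde r_u-o$.

To make $P$ a martingale, let $\tilde P$ be $\tilde r_{u+1}-o$ clipped to $[-\rho,\rho]$, and let
$\delta_u=\E_u\tilde P-P_u$. With probability $|\delta_u|/(|\delta_u|+\rho/2)$, decided by a private
coin, set $P_{u+1}=P_u-\frac\rho2\operatorname{sign}\delta_u$ and end the piece at $u+1$. Otherwise set
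$P_{u+1}=\tilde P$, and end the piece if $|\tilde P|>\rho/2$ or $u+1=\sigma'$.

Then $P$ is a martingale bounded by $\rho$. The vector $\check X-\bar y-Pz$ has maximum norm at most
$9$, and lies in $\Cu_u$ until the piece ends. So each piece is a plan. We have
\[
|\delta_u|\le|\E_u(r_{u+1}-r_u)|+2\E_u(r_{u+1}-r_u)^2/\rho .
\]
A piece ended by $|\tilde P|>\rho/2$ has moved $r$ by at least $\rho/4$. By \eqref{eq:rvar} and the
Doob decomposition of $r$, the expected number of pieces is at most $K_3/\rho^2$. Here $K_3$ is modest
and does not depend on $\rho$ or $\alpha$.

The points in the definition of $g_u$ are convex combinations of $X,y^+,y^-$, with weight at most
$5\rho$ on each of $y^\pm$. Before $\sigma'$, all three have $\bar U\le K$. Hence
\[
g_u\le\bar f_u[X]+5\rho\big(\bar f_u[y^+]+\bar f_u[y^-]\big).
\]
On the triangle spanned by these three points, $\bar W$ is convex with values in $[-1,K]$, and
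$\check X$ has barycentric coordinates at least $4\rho$. So replacing $(1-\alpha)\check X+\alpha\bar y$ by
$\check X$ in \eqref{eq:plan} costs $O(\alpha K/\rho)$.

Sum \eqref{eq:plan} over the pieces. At the start, $\check X_{u_0}=X_{u_0}$. At the end,
\[
\bar W(\check X_{\sigma'})\le\bar W(X_{\sigma'})+8\rho\big(1+\bar U(y_{\sigma'})\big).
\]
By \eqref{eq:super}, $\E[\sum\bar f[y^\pm]+\bar U(y^\pm_{\sigma'})]\le K_1+1$. The terms in $\lambda'$
telescope, and we obtain
\[
W(X_{u_0})\le\E_{u_0}\big[f_{u_0,\sigma'}[X]+W(X_{\sigma'})\big]
+O\big(\rho K+\alpha KK_3/\rho^3\big).
\]
A single step loses at most $\alpha$, because $W\le\alpha+\T W$. Sum over the moves and steps, and choose
first $\rho$ and then $\alpha_*$ small enough. \qed

\subsection{Proof of Lemma \ref{lm:compare}}

Put $\psi^V=V-U$ and $\psi^W=W-U$, both with values in $[-1,0]$, and put $e=W-V$. Let
\[
\epsilon=\frac{\eta}{800(d+2)},\qquad c=\frac{\epsilon\eta^2}{32}.
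\]
Choose $\beta$ with $\kappa\beta\le c/100$. Put $\gamma=100(d+2)\beta$, and choose $\theta$ as in the
statement. The parameters $K,\rho,\alpha$ are fixed in Step 3, with $\alpha K\le c/1000$.

\textbf{Step 1: the explorers.} For each level $l$, we define a trajectory $R=R^l$ that equals $x^*$ up
to time $t_0$. Afterwards, by default, it follows a greedy library trajectory to the end of the window,
and crosses into the next window by a step that is optimal for $V$.

Suppose $R$ is in default mode at a time $s\ge t_0$ in a level-$l$ interval $I$, with $s<t:=\max I$. Let
$(y,\lambda)$ be the smoothed pair from $R_s$ to time $t$, and define
\[
\Omega=\max\Big\{|\psi_t(x')-\psi_s(R_s)|:\ \psi\in\{\psi^V,\psi^W\},\ x'\in3\Q,\
F(x',\lambda_t)\le\gamma/\eta\Big\}.
\]
If $\E_s\Omega>\eta/4$, the explorer makes a \emph{trial}. It follows $y$, and at time $t$ it splits $y_t$
into a maximizer $x'$, with probability $\epsilon/(1+\epsilon)$, and the point $y_t+\epsilon(y_t-x')$. Both
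points lie in $3\Q$. It then returns to default mode.

Since $8\epsilon\gamma/\eta=\beta$, Lemma~\ref{lm:smooth} shows that the split has excess at most
$(d+2)\beta$, and the whole trial has expected excess at most $2\kappa\beta$. Moreover,
\[
\E_s\sum_\psi\big(\psi_t(R_t)-\psi_s(R_s)\big)^2\ge\tfrac\epsilon2\,\E_s\Omega^2\ge c .
\]
By \eqref{eq:lib} and the convexity of $U+\psi$, a trial or a default segment decreases each $\psi(R)$ by
at most $c/20$ in expectation. A step between windows decreases it by at most $1$. Let $m$ be the expected
number of trials. There are at most $m+B$ default segments in expectation. Lemma~\ref{lm:var}, applied to
$-\psi(R)$ at the ends of all these segments, gives
\[
cm\le2+4\big((2m+B)c/20+B\big),\qquad\text{so}\qquad m\le11B/c .
\]
The expected total excess of $R$ inside windows after $t_0$ is therefore at most $B$. Since
$0\le U-V\le1$, it follows that $\C^V_T[R]\le2B$.

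\textbf{Step 2: two mixtures.} Extend $X$ and $Y$ to all times by
\[
X=(1-\omega)x^*+\theta\hat x+\theta\sum_lR^l,\qquad
Y=(1-\omega)\hat x+\theta x^*+\theta\sum_lR^l .
\]
Call $x^*,\hat x,R^1,\dots,R^\nu$ the \emph{components}. Each has weight at least $\theta$ in both
mixtures and satisfies $\C^V_T\le5B$. In particular, $\C^V_T[X]=O(\eta)$.

For $Z\in\{X,Y\}$, with weights $\theta_i$ on the components $x^i$, put
$\mathcal J^Z_u=\sum\theta_iU_u(x^i_u)-U_u(Z_u)$. Let $\mathcal J=\mathcal J^X+\mathcal J^Y$. At any
stopping time, convexity of the costs gives
\[
\E\mathcal J^Z_\sigma\le1+\sum\theta_i\C^V_\sigma[x^i]-\C^V_\sigma[Z]\le6B .
\]
For any dual $\mu$, we have $\sum\theta_iF(x^i,\mu)=F(Z,\mu)+\mathcal J^Z$. So every convex combination
$X'$ of the components satisfies
\begin{equation}\label{eq:dom}
F(X',\mu)\le\big(F(Z,\mu)+\mathcal J\big)/\theta .
\end{equation}

An interval $I$ of level $l$ is spoiled at the first time $u\ge t_0$ at which $R^l$ starts a trial, or at
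which $\E_uA_{u,\max I}>\gamma/100$ for $X$, for $Y$ or for a component. Each of these trajectories has
expected total excess $O(B)$ inside windows. Together with Step 1, this shows that the expected number of
spoiled intervals is modest. The bound does not depend on $K,\rho,\alpha$ or $W$.

\textbf{Step 3: following $X$.} Traverse the times from $t_0$ as in Lemma~\ref{lm:cover}. Consider a move
from time $s$ in an interval $I$ of level $l$ that ends at $t$. Let $R=R^l$, and let $\lambda$ and $\Omega$
be as in Step 1, so that $\E_s\Omega\le\eta/4$. Let $\lambda^X,\lambda^Y$ be the tangent duals at $X_s,Y_s$.
The move ends at the first time $u$ at which one of the following holds, checked in this order:
\begin{enumerate}
\item[(i)] $u=t$ or $u=\tau_I$;
\item[(ii)] $F(R_u,\lambda_u)+F(X_u,\lambda^X_u)+F(Y_u,\lambda^Y_u)>\gamma/2$, or $\E_u\Omega>\eta$;
\item[(iii)] $\mathcal J_u>B/\eta$;
\item[(iv)] $F(X_u,\lambda_u)\le\gamma$ and $F(Y_u,\lambda_u)\le\gamma$.
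\end{enumerate}
Cases (iii) and (iv) terminate the traversal, as does reaching time $T$. The sum in (ii) starts at most at
$\gamma/100$, and the three expected excesses total at most $3\gamma/100$. So (ii) has probability at most
$0.08+0.25$. By Lemma~\ref{lm:cover}, the expected number of moves and steps is at most a modest number $m'$.

We apply Lemma~\ref{lm:track} to the move. For $Z\in\{X,Y\}$, take the triple $\lambda'=\lambda^Z$,
$X^\pm=X\pm\theta(Z-R)$. Both $X^\pm$ are convex combinations of the components. If the move does not end at
once, their expected excess on $[s,t]$ is at most $\gamma/100+2\mathcal J_s\le1+2B/\eta$.

Before the move ends, (iv) fails, so some $Z$ has $h:=F(Z_u,\lambda_u)>\gamma$. Since (ii) fails,
\[
\ell(X^+)-\ell(X^-)=2\theta\big(h-F(Z,\lambda^Z)-F(R,\lambda)+F(R,\lambda^Z)\big)\ge\theta h .
\]
Since (iii) fails, \eqref{eq:dom} gives
\[
F(X^\pm,\lambda)\le(h+B/\eta)/\theta,\qquad F(X^\pm,\lambda^Z)\le(\gamma+B/\eta)/\theta .
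\]
As $h>\gamma$, condition \eqref{eq:valid} holds with a modest $K_1$ that depends only on
$B,\eta,\gamma,\theta$. Fix $K,\rho,\alpha$ by Lemma~\ref{lm:track} with tolerance $\eta/m'$, and also require
$\alpha\le\eta/m'$ and $\alpha K\le c/1000$. If $\sigma$ is the termination time, summing over the moves and
steps gives
\begin{equation}\label{eq:follow}
\C^W_{t_0}[X]\le\C^W_\sigma[X]+\eta=\C^V_\sigma[X]+\E e_\sigma(X_\sigma)+\eta .
\end{equation}

\textbf{Step 4: termination.} At time $T$ we have $e=0$. Case (iii) has probability at most $12\eta$ by
Step 2, and $0\le e\le1$. In these two cases put $\tau=\sigma$.

In case (iv), put $\tau=t$ and $u=\sigma$. Let $y$ be the greedy trajectory from $X_u$. Each
$x\in\{y,X,Y\}$ has $\E_uF(x_t,\lambda_t)\le2\gamma$, because (i) fails and (iv) holds. So
$F(x_t,\lambda_t)\le\gamma/\eta$ except with probability $2\eta$. Since $\E_u\Omega\le\eta$,
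\[
\E_u|\psi_t(x_t)-\psi_s(R_s)|\le3\eta\qquad(\psi\in\{\psi^V,\psi^W\},\ x\in\{y,X,Y\}).
\]
We use this three times. With \eqref{eq:lib} for $y$, it gives $\psi^W_u(X_u)\le\psi^W_s(R_s)+4\eta$. For
$X$, since $A_{u,t}[X]\ge0$, it gives
\[
\psi^V_u(X_u)\ge\psi^V_s(R_s)-3\eta-\E_u\big[f_{u,t}[X]+V_t(X_t)-V_u(X_u)\big].
\]
For $Y$, it gives $\E_ue_t(Y_t)\ge\psi^W_s(R_s)-\psi^V_s(R_s)-6\eta$. Combining the three bounds and taking
expectations over all cases,
\[
\E e_\sigma(X_\sigma)\le\E e_\tau(Y_\tau)+\C^V_\tau[X]-\C^V_\sigma[X]+O(\eta).
\]
By \eqref{eq:follow} and $\C^V_\tau[X]=O(\eta)$, we get $\C^W_{t_0}[X]\le\E e_\tau(Y_\tau)+O(\eta)$. Finally,
convexity and $\omega B\le\eta$ give
\[
\E e_\tau(Y_\tau)=\C^W_\tau[Y]-\C^V_\tau[Y]\le\C^W_\tau[\hat x]+O(\eta)-\C^V_{t_0}[Y].
\]
This proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm:tree}}

\textbf{Step 1: stable averages.} Let $W^0=U$ and $W^{j+1}=\Sa_{\alpha_j}W^j$. By Lemma~\ref{lm:S}, this
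sequence decreases, lies between $V$ and $U$, and satisfies $\T W^j\le W^j$. By Lemma~\ref{lm:compute} and
induction,
\[
W^{j+1}-j\eta/J\le\widehat W^j\le W^j+j\eta/J .
\]
Put $W_{(j)}=n^{-1}\sum_{i=j}^{j+n-1}W^i\le W^j$. By Lemma~\ref{lm:S}(a),
\[
\Sa_\alpha W_{(j)}\ge\frac1n\sum_{i=j}^{j+n-1}W^{i+1}\ge W_{(j)}-\frac1n ,
\]
so $W_{(j)}$ is $\alpha$-stable. The averages over $j<J$ of $W^j$ and of $W_{(j)}$ are both within $O(\eta)$
of $G$.

\textbf{Step 2: each block is nearly optimal.} Let $\hat x$ be a trajectory from line 3 of Algorithm 1, ending
at time $t_0$. Let $x^*$ be an optimal trajectory from the same point. By Lemma~\ref{lm:smooth}(a),
\begin{equation}\label{eq:near}
\C^G_{t_0}[\hat x]\le\C^G_{t_0}[x]+\eta\quad\text{for every trajectory $x$ from that point.}
\end{equation}
Fix $j<J$, and continue $\hat x$ after $t_0$ by the minimizers in $\T W^j$. Since $\T W^j\le W^j$, for every
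stopping time $\tau\ge t_0$,
\[
\C^V_\tau[\hat x]\le\C^{W_{(j)}}_\tau[\hat x]\le\C^{W^j}_\tau[\hat x]\le\C^{W^j}_{t_0}[\hat x]\le5 .
\]
The last bound follows from \eqref{eq:near} with $x=x^*$. Lemma~\ref{lm:compare} now gives
\[
\C^{W_{(j)}}_{t_0}[X]+\C^V_{t_0}[Y]\le\C^{W^j}_{t_0}[\hat x]+O(\eta).
\]
Up to time $t_0$, the trajectories $X,Y,\hat x$ do not depend on $j$. Averaging over $j$ and applying
\eqref{eq:near} to $X$, we get $\C^V_{t_0}[Y]=O(\eta)$.

It remains to pass from $Y$ to $\hat x$. Let $\lambda$ be the dual in the smoothed pair of $\hat x$, with gaps
measured against $G$. Put $1/\epsilon=\max\{1,8F(x^*_{t_0},\lambda_{t_0})/\beta\}$. By \eqref{eq:super},
$\E[1/\epsilon]=O(1/\beta)$. Restrict $G$ and $V$ to the line $r\mapsto\hat x_{t_0}+r(x^*_{t_0}-\hat x_{t_0})$, on
which $Y_{t_0}$ is the point $r=\omega$. By convexity, the bounds $-1\le G-V\le2$ and
Lemma~\ref{lm:smooth}(b),
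\[
\frac{V(\omega)-V(0)}\omega\ge\frac{G(0)-G(-\epsilon)-3}\epsilon\ge G(1)-G(0)-\frac4\epsilon
\ge\frac{G(\omega)-G(0)}\omega-\frac4\epsilon .
\]
Hence $\E[(G-V)(Y_{t_0})-(G-V)(\hat x_{t_0})]=O(\omega/\beta)=O(\eta)$. Applying \eqref{eq:near} to $Y$ gives
$\C^V_{t_0}[\hat x]\le\C^V_{t_0}[Y]+O(\eta)=O(\eta)$.

The concatenated policy has at most $B$ blocks, so its cost exceeds $V$ by $O(B\eta)$. For small $c_0$, the
output is within $1/(4B)=\mathcal E/2$ of $V$. Line 1 takes four successive calls and line 3 takes one. Line 2
takes a modest number of calls in dimension $d-1$.

\textbf{Step 3: the recursion.} Start from the error bound $N(T+1)$, so that $O(\log N)$ phases suffice. Fix
$B_0=\lceil T^{1/k}\rceil+1$ for the whole recursion. For a problem of depth $T'\le B_0$, use backward
induction. Otherwise choose $T'/(2B_0)<2^\nu\le T'/B_0$ if $T'\ge2B_0$, and $\nu=1$ if not, in which case
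backward induction may be used as well. Then $B=O(B_0)$. The number of rounds satisfies
\[
R_d(T',N)\le C\log N\,\Big[R_d(T'/B_0,N^C)+(B_0\log N)^C\,R_{d-1}(T'/B_0,N^C)\Big].
\]
The recursion has depth at most $k$, and the logarithms of all sizes are at most $C^k\log N$. The second term is
taken at most $d$ times along any branch. Hence
\[
R_d(T,N)\le(2C^{k+1}\log N)^k\,(B_0C^k\log N)^{Cd}\cdot2B_0 .
\]
The work per node and round is at most the product of $k+1$ polynomials in the successive sizes. Enlarging $C$
gives the stated bounds. \qed

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor}}

Subtract from $f_t$ its value at the reference point. Extend it to $\Q^2$ by
\[
\min\big\{f_t(x',y',\xi)+L\|(x,y)-(x',y')\|_2:\ x'\in\mathcal X_{t-1},\ y'\in\mathcal X_t\big\}.
\]
The extension is convex and $L$-Lipschitz, and can be evaluated on a grid. It is at least the value of $f_t$ at
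the projections of $x$ and $y$. So we may work on $\Q$ and output projected decisions. Rescale the costs so that
$\delta=1$.

Let $Q_t$ be the cost-to-go function after the history $\xi_{1:t}$. It is $L$-Lipschitz and bounded by $O(TL)$.
Consider a conditionally sampled scenario tree with $2^b$ children per node, and let $\widetilde Q_t$ be the
cost-to-go function at its root. At each node, apply Hoeffding's inequality on a grid to the true cost-to-go
functions of the children. The Bellman operator is nonexpansive, so the errors of the stages add up. Hence
$\E\|\widetilde Q_t-Q_t\|_\infty\le1/(8T)$ for some $b=O(\log N)$.

Replace each node and its children by a binary tree of depth $b$. On its first $b-1$ levels use the cost
$L(\|y_0-x\|_1+\|y_1-x\|_1)$, which makes it optimal to pass the state on unchanged. On its last level use
$\frac12\sum_if_{s+1}(x,y_i,\xi^i_{s+1})$, where $\xi^0_{s+1},\xi^1_{s+1}$ are the two sampled children. This is a
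tree problem of dimension $d$, depth $O(T\log N)$ and size $N^{O(1)}$, with root value $\widetilde Q_t$.

Solve it by Theorem~\ref{thm:tree} and Lemma~\ref{lm:lazy}, sampling each node on first use. Clip the result to the
known range of $Q_t$. This gives $\widehat Q_t$ with $\E\|\widehat Q_t-Q_t\|_\infty\le1/(4T)$. Choose $x_t$ to minimize
$f_t(x_{t-1},\cdot,\xi_t)+\widehat Q_t$ within $1/(2T)$. The expected Bellman loss is at most $1/T$ per stage, so the
error is at most $1$. The cost bound follows after enlarging $C$.

For the corollary, cut the stages into blocks of length $\lceil4L\sqrt d/\varepsilon\rceil$. Solve each block from the
current state, with no terminal cost, to error $\varepsilon/2$ per stage. The decisions of an optimal policy for
\eqref{P} are feasible in each block. Changing the state that enters a block raises their cost by at most $2L\sqrt d$.
The total error is therefore at most $\varepsilon T$, and Theorem~\ref{thm:main} is applied with
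$N=\varepsilon^{-O(1)}$. \qed

\end{document}
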